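\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bc}{{\mathbb C}}
\newcommand{\bq}{{\mathbb Q}}
\newcommand{\bp}{{\mathbb P}}
\newcommand{\Lg}{{\mathfrak g}}
\newcommand{\Lb}{{\mathfrak b}}
\newcommand{\Lt}{{\mathfrak t}}
\newcommand{\Lu}{{\mathfrak u}}
\newcommand{\Lc}{{\mathfrak c}}
\newcommand{\Ld}{{\mathfrak d}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\cu}{{\mathcal U}}
\newcommand{\cx}{{\mathcal X}}
\newcommand{\cj}{{\mathcal J}}
\newcommand{\wM}{{\widetilde M}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dlog}{\operatorname{dlog}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
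\newtheorem{exam}{Example}
\newtheorem{rem}{Remark}
\renewcommand{\qedsymbol}{$\bullet$}

\begin{document}
\title{Folded galleries, character varieties and the curious hard Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the curious hard Lefschetz conjecture for the intersection cohomology of the
character variety of a closed surface of genus $g\ge 2$, for every connected complex
reductive group $G$. To do so, we puncture the surface and require the monodromy around the
puncture to lie in a Borel subgroup. Such a representation determines a closed gallery in the
building of $G$. Retracting the gallery onto an apartment decomposes the space of these
representations into cells $(\bc^*)^a\times\bc^b$, indexed by positively folded galleries,
and a count of walls shows that $a+2b$ is the same for all cells. This gives the Lefschetz
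property for generic monodromy. We then show that the same property forces the vanishing
cycles of the family of stable parabolic representations to be zero, which allows us to let
the monodromy tend to the identity.
\end{abstract}

\section*{Introduction}
This article connects the positively folded galleries of Gaussent and Littelmann \cite{GL}
with the Hodge theory of character varieties. The outcome is a proof of the curious hard
Lefschetz conjecture for the intersection cohomology of these varieties, for an arbitrary
connected reductive structure group.

Let $G$ be a connected complex reductive group, let $z\in G$ be central, and set
$$
\mu:G^{2g}\rightarrow G,\qquad \mu(a_1,b_1,\ldots,a_g,b_g)=z^{-1}[a_1,b_1]\cdots[a_g,b_g].
$$
The {\it character variety} is the affine quotient $M=\mu^{-1}(1)/\!/G$. For $z=1$ it
parametrizes the completely reducible $G$--local systems on a closed surface of genus $g$.
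It is in general singular. Goldman's symplectic form \cite{Go} defines a class
$\kappa\in H^2(M,\bc)$, and the intersection cohomology $IH^*(M)$ carries a mixed Hodge
structure. Put $d=\dim M$. The {\it curious hard Lefschetz property} says that
\begin{equation}\label{chl}
\kappa^k:\ \Gr^W_{d-2k}IH^j(M,\bc)\longrightarrow \Gr^W_{d+2k}IH^{j+2k}(M,\bc)
\quad\hbox{is bijective for all } j,k\ge 0 .
\end{equation}

Hausel and Rodriguez-Villegas \cite{HRV} conjectured (\ref{chl}) for $G=GL_n$ and $z$ a
primitive $n$--th root of unity, in which case $M$ is smooth, and they proved it for $n=2$.
Their conjecture was settled by Mellit \cite{Me}. It also led to the $P=W$ conjecture
\cite{dCHM}, which in this coprime situation is now a theorem for $GL_n$ \cite{MS}, \cite{HMMS},
and hence for $SL_n$ with $n$ prime \cite{dCMS}. For singular $M$ and arbitrary $G$,
the property (\ref{chl}) is predicted by the $PI=WI$ conjecture of de Cataldo and Maulik
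(see \cite{dCM}, \cite{FM}), under which it becomes the relative hard Lefschetz theorem for the
Hitchin map. Felisetti and Mauri \cite{FM} proved this for $GL_n$ and $SL_n$ when $g=1$ or
$(g,n)=(2,2)$. There is numerical evidence in rank two \cite{Ma} and, for other groups, on
punctured surfaces with generic monodromy \cite{KNWG}. To our knowledge (\ref{chl}) has
remained open in general. We prove it here; we do not prove $PI=WI$ itself.

Fix a Borel subgroup $B=TU$, let $Y=\mu^{-1}(B)$, and let $F:Y\rightarrow T$ be the toral
part of $\mu$. A generic stability condition singles out an open subset $Y^s\subset Y$. We
write $Y^s_t$ for its fibre over $t$, and $\wM_t=Y^s_t/B$. The steps of the proof can be read
off from the following diagram, in which $\cu$ is the unipotent variety of $G$:
$$
\begin{array}{ccccccc}
Y&\supset&Y^s_1&\longrightarrow&\wM_1&&\\[2pt]
\downarrow&&&&\downarrow&&\\[2pt]
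\hbox{closed galleries in the building}&&&&\mu^{-1}(\cu)/\!/G&\supset&M\\[2pt]
\phantom{\hbox{\it\small retraction}}\downarrow\hbox{\it\small retraction}&&&&&&\\[2pt]
\hbox{closed positively folded galleries}&&&&&&
\end{array}
$$
The left column is the method of \cite{GL}: one retracts a variety of galleries onto an
apartment, and reads off the shape of each fibre from the folds and the load-bearing walls.
In our situation it yields (see Theorem~\ref{cells} and Proposition~\ref{cellprop}):

\begin{thmA}
The variety $Y$ is a finite disjoint union of cells $C\simeq(\bc^*)^a\times\bc^b$, indexed by
closed positively folded galleries, and $a+2b=2g\dim G$ for each of them. If $1\in F(C)$, then
the natural $2$--form on $G^{2g}$ restricts on $C$ to a translation invariant symplectic form of
the factor $(\bc^*)^a$.
\end{thmA}

The strategy of deducing (\ref{chl}) from such a decomposition is due to Mellit \cite{Me}, who
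carried it out for $GL_n$ and generic monodromy; see also Lam and Speyer \cite{LS} for cluster
varieties. The auxiliary puncture and the appeal to Springer theory also occur in \cite{Me}.
There the nondegeneracy of the form is obtained from Seifert surfaces. Here it follows from
the identity $a+2b=2g\dim G$, so the type of $G$ plays no r\^ole.

Theorem A gives the Lefschetz property of $\wM_t$ for generic $t$. The main difficulty is the
passage to $t=1$. The family is not proper, and the contracting $\bc^*$--action which solves
the analogous problem for quiver varieties \cite{CBV} is not available. We show instead that
the vanishing cycles have the Lefschetz property themselves, and that this is incompatible
with a Hamiltonian $\bc^*$--action with finite stabilizers unless they are zero. Let $T_0$ be
the intersection of $T$ with the derived group. We obtain (see Theorem~\ref{deformation} and
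Corollary~\ref{resolution}):

\begin{thmB}
For $t$ in a neighbourhood of $1$ in $T_0$, the groups $H^*(\wM_t)$ form a variation of mixed
Hodge structure of Hodge--Tate type, and each $\wM_t$ has the curious hard Lefschetz property.
\end{thmB}

The decomposition theorem, applied to the right column of the diagram, exhibits $IH^*(M)$ as a
direct summand of $H^*(\wM_1)$. This leads to the main result (see Theorem~\ref{main}).

\begin{thmC}
Let $g\ge2$, let $G$ be any connected complex reductive group and let $z\in G$ be central.
Then $IH^*(M)$ is of Hodge--Tate type and $(\ref{chl})$ holds.
\end{thmC}

Section~\ref{charvar} fixes the notation and constructs the class $\kappa$, and
section~\ref{lefschetz} contains the linear algebra. The {\it galleries} and the cells are
introduced in section~\ref{galleries}, and in section~\ref{form} we compute the $2$--form on a
cell. Section~\ref{stability} describes the {\it unstable locus} in terms of Levi subgroups.
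The vanishing criterion is proved in section~\ref{vanishing}. The last two sections contain
the proofs of Theorems B and C.

\section{The Character Variety}\label{charvar}
Let $G'$ be the derived group of $G$, let $W$ be the Weyl group, and assume $g\ge1$. Put
$$
T_0=T\cap G',\qquad r=\dim T_0,\qquad N=\dim U,\qquad D=2g\dim G .
$$
Lie algebras are denoted by gothic letters. For a Levi subgroup $L$ we write $L'$, $D_L$, $Y_L$,
etc.\ for the corresponding objects, formed with the same $z$ and with $B_L=B\cap L$. For the
sake of induction we allow $z\notin G'$. In that case $\mu$ avoids a neighbourhood of $\cu$ and
$M$ is empty.

Fix a nondegenerate invariant symmetric form $(\,,)$ on $\Lg$ which is rational and positive
definite on the cocharacters of $T$. The group $G$ acts on $G^{2g}$ by conjugation. If $\Lc_\rho$
is the Lie algebra of the stabilizer of $\rho\in G^{2g}$, then the image of the differential of
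$\mu$, translated to $\Lg$, is \cite{Go}
\begin{equation}\label{image}
\operatorname{Im}d\mu_\rho=\Lc_\rho^\perp .
\end{equation}
A point $\rho$ is called {\it irreducible} if its entries do not lie in a common proper
parabolic subgroup. By \cite{Ri}, this is equivalent to the orbit being closed and $\Lc_\rho$ being
the centre of $\Lg$. The following lemma is well known; we include a proof.

\begin{lem}\label{dense}
If $g\ge2$, then the irreducible points are dense in $R=\mu^{-1}(1)$. Hence $R$ has pure
dimension $D-\dim G'$ and $M$ has pure dimension $D-2\dim G'$.
\end{lem}
\begin{proof}
Every component of $R$ has dimension at least $D-\dim G'$, and by (\ref{image}) equality holds
at irreducible points. Let $P=LU_P$ be a proper parabolic subgroup, let $n=\dim U_P$ and
$c=\dim Z(L)-\dim Z(G)\le n$. The fibres of $R\cap P^{2g}\rightarrow R_L$ are closed subsets of
$U_P^{2g}$. If $a_1\in L$ does not commute with some $u\in U_P$, then replacing $b_1$ by $b_1u$
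changes $\mu$, so the fibre is a proper subset. This happens on a dense open subset of $R_L$,
since $a_1$ may be multiplied by any element of $Z(L)^\circ$. By induction on the dimension of
the group, $G\cdot(R\cap P^{2g})$ has dimension at most
$$
n+(D_L-\dim L')+2gn-1=D-\dim G'+(3-2g)n+c-1<D-\dim G' .
$$
There are only finitely many $P$ up to conjugacy, and the lemma follows.
\end{proof}

\subsection{The $2$--form}
For two $G$--valued functions $x,y$ put $(x|y)=(x^{-1}dx\wedge dy\,y^{-1})$, and more generally
$(x_1|\cdots|x_n)=\sum_{k\ge2}(x_1\cdots x_{k-1}|x_k)$. This is the notation of \cite{Me}.
Consider on $G^{2g}$ the invariant algebraic $2$--form
$$
\omega=\tfrac12\,(a_1|b_1|a_1^{-1}|b_1^{-1}|\cdots|a_g|b_g|a_g^{-1}|b_g^{-1}).
$$
It makes $G^{2g}$ a quasi-Hamiltonian space with moment map $\mu$ (see \cite{AMM}, and \cite{Bo} for
complex groups). In particular, $\omega$ is nondegenerate at every point where $-1$ is not an
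eigenvalue of $\Ad\mu$, and its contraction with the vector field of $\xi\in\Lg$ is
\begin{equation}\label{moment}
\iota_\xi\omega=\tfrac12\,(\mu^{-1}d\mu+d\mu\,\mu^{-1},\xi).
\end{equation}

\subsection{The class $\kappa$}
Let $\Ld\subset\Lt$ be a small $W$--stable open ball around $0$. The exponential maps the set of
elements of $\Lg$ whose semisimple part is conjugate into $\Ld$ isomorphically onto an invariant
open neighbourhood $\co$ of $\cu$. Let $e_s$ be the pull-back of the right invariant
Maurer--Cartan form under $x\mapsto\exp(sx)$, and put
$\varpi=\frac12\int_0^1(e_s\wedge\partial_se_s)\,ds$. On $\mu^{-1}(\co)$, the form
$\omega-(\log\mu)^*\varpi$ is closed and has the ordinary moment map $\log\mu$
(\cite{AMM}, \S3; the construction goes back to \cite{Je}). In the Cartan model for a maximal
compact subgroup, the form and its moment map define a class
$$
\kappa\in H^2_G(\mu^{-1}(\co),\bc).
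$$
We denote all its restrictions by $\kappa$. If a reductive subgroup acts on a subvariety with finite
stabilizers and a geometric quotient, then the equivariant cohomology is the cohomology of the
quotient, and we get a class $\kappa$ on the part of the quotient where $\mu\in\co$. We need two
properties:
\begin{itemize}
\item[(K1)] For a Levi subgroup $L$, the class $\kappa$ restricts on $L^{2g}$ to the class
$\kappa$ of $L$.
\item[(K2)] On a submanifold on which $\mu$ has values in $B\cap\co$, the ordinary cohomology
class underlying $\kappa$ is $[\omega]$.
\end{itemize}
The first is clear from the formulas. For the second, note that $\log\mu$ has values in $\Lb$.
The pairing on $\Lb$ factors through $\Lt$, so $\varpi$ restricts on $\Lb$ to a multiple of
$(dx\wedge dx)=0$.

\begin{lem}\label{descent}
The restriction of $\kappa$ to $\mu^{-1}(\cu)$ comes from a unique class in $H^2(M^u,\bc)$,
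where $M^u=\mu^{-1}(\cu)/\!/G$.
\end{lem}
\begin{proof}
Let $K\subset G$ be maximal compact. By \cite{Ne}, the variety $\mu^{-1}(\cu)$ retracts
$K$--equivariantly onto a closed subset $E$ with $E/K=M^u$. The classifying space of a
stabilizer $K_\rho$ has no rational $H^1$. By the Leray spectral sequence it therefore suffices
to show that $\kappa$ vanishes in $H^2(BK_\rho,\bc)$ for all $\rho\in E$. There it is the linear form
$\xi\mapsto(\log\mu(\rho),\xi)$, up to sign. This is zero because $\xi$ is semisimple and
$\log\mu(\rho)$ is a nilpotent element commuting with $\xi$.
\end{proof}

The class $\kappa$ in (\ref{chl}) is the restriction of this class to $M\subset M^u$. On the
irreducible locus it is represented by the form induced by $\omega$, which is Goldman's form.

\section{Lefschetz Modules}\label{lefschetz}
We always sum over all cohomological degrees, and we suppress shifts of degree.

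\begin{dfn}
A {\it $\kappa$--module} is a finite dimensional rational mixed Hodge structure $V$, together
with an endomorphism $\kappa$ of $V_\bc$ such that $\kappa W_i\subset W_{i+4}$. Morphisms are
morphisms of mixed Hodge structures which commute with $\kappa$. Let $c$ be an even integer.
We call $V$ {\it Lefschetz of centre $c$} if it is of Hodge--Tate type and
$\kappa^k:\Gr^W_{c-2k}V_\bc\rightarrow\Gr^W_{c+2k}V_\bc$ is bijective for all $k\ge0$.
\end{dfn}

\begin{lem}\label{linear}
\begin{itemize}
\item[(i)] A direct summand of a Lefschetz module of centre $c$ is Lefschetz of centre $c$. If two of
the modules in a periodic exact sequence $V'\rightarrow V\rightarrow V''\rightarrow V'$ are Lefschetz
of centre $c$, then so is the third.
\item[(ii)] Let $V'$ be Lefschetz of centre $c'$, and let $V$ be an iterated extension of
Lefschetz modules of centres smaller than $c'$. Then every morphism $V\rightarrow V'$ is zero.
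\end{itemize}
\end{lem}
\begin{proof}
Part {\it (i)}, which is used in the same way in \cite{LS} and \cite{Me}, follows from the exactness
of $\Gr^W$ and the five lemma. For {\it (ii)} we may assume that $V$ is Lefschetz of centre $c<c'$.
Then $\Gr^WV_\bc$ is generated under $\kappa$ by primitive vectors, that is, by vectors $v$ of weight
$c-2k$, $k\ge0$, with $\kappa^{k+1}v=0$. Write $c-2k=c'-2k'$. Since $k'\ge k+1$, the map
$\kappa^{k+1}$ is injective on $\Gr^W_{c'-2k'}V'_\bc$, so $v$ is mapped to zero. A morphism of mixed
Hodge structures which is zero on $\Gr^W$ is zero.
\end{proof}

\begin{exam}\label{torus}
A class in $H^2(X,\bc)$ has weight at most $4$, so it makes $H^*(X)$ and $H^*_c(X)$ into
$\kappa$--modules. If $X$ is an orbifold of pure dimension $e$, then by Poincar\'e duality $H^*(X)$
is Lefschetz of centre $c$ if and only if $H^*_c(X)$ is Lefschetz of centre $2e-c$. If $X$ is a torus of
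dimension $a$ and $\kappa$ is the class of a translation invariant symplectic form, then $H^*(X)$ is
an exterior algebra on classes of weight $2$, and it is Lefschetz of centre $a$. The Tate twist $(-b)$
raises the centre by $2b$.
\end{exam}

\section{Galleries}\label{galleries}
We view the points of $G/B$ as the chambers of the spherical building of $G$, and the elements of $W$ as
the chambers of the standard apartment. The {\it retraction} centred at $B$ sends the cell $BwB/B$ to $w$.
Let $(s_1,\ldots,s_k)$ be a word in the simple reflections, not necessarily reduced. The following
notions are those of \cite{GL}, with the chamber $B$ in place of a chamber at infinity.

\begin{dfn}
A {\it gallery} of type $(s_1,\ldots,s_k)$ is a sequence of chambers
$(\Gamma_0=B,\Gamma_1,\ldots,\Gamma_k)$ such that $\Gamma_{j-1}$ and $\Gamma_j$ are in relative
position $s_j$. A {\it combinatorial gallery} of this type is a sequence
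$\delta=(\delta_0=1,\delta_1,\ldots,\delta_k)$ in $W$ with
$\delta_j\in\{\delta_{j-1},\delta_{j-1}s_j\}$. The $j$--th step is a {\it fold} if
$\delta_j=\delta_{j-1}$, and a {\it crossing} otherwise. It is {\it load-bearing} if
$\delta_js_j<\delta_j$, i.e., if its wall separates $\delta_j$ from the centre. We call $\delta$
{\it positively folded} if all folds are load-bearing. A gallery of either kind is {\it closed} if
it ends in its first chamber.
\end{dfn}

The next lemma is the spherical counterpart of the description of the fibres in \cite{GL}. For
reduced words it goes back to Deodhar \cite{Deo}.

\begin{lem}\label{fibre}
The variety of galleries which retract onto $\delta$ is empty unless $\delta$ is positively folded. In
that case it is isomorphic to $(\bc^*)^f\times\bc^h$, where $f$ is the number of folds and $h$ is the
number of load-bearing crossings. If $\delta$ is closed, then $f+2h=k$.
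\end{lem}
\begin{proof}
Put $U_w=U\cap wU^-w^{-1}$, and let $\dot w$ be a representative of $w$. Suppose
$\Gamma_{j-1}$ retracts onto $w$. Then $\Gamma_{j-1}=u\dot wB$ for a unique $u\in U_w$, which depends
regularly on $\Gamma_{j-1}$. The possible $\Gamma_j$ are the chambers $u\dot wx_\alpha(c)\dot s_jB$,
$c\in\bc$, where $x_\alpha$ parametrizes the root subgroup of the simple root of $s_j$. If $ws_j>w$, they all
retract onto $ws_j$. If $ws_j<w$, the one with $c=0$ retracts onto $ws_j$ and the others retract onto $w$.
This proves the first two claims. The length of $\delta_j$ rises by one at a load-bearing crossing and
drops by one at any other crossing, so a closed $\delta$ has $h$ crossings of each kind.
\end{proof}

Let $\rho\in G^{2g}$ with $a_i\in Bw_iB$ and $b_i\in Bw_i'B$. Applying the partial products of the word
$a_1b_1a_1^{-1}b_1^{-1}a_2\cdots b_g^{-1}$ to $B$, we get a sequence of chambers in relative positions
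$w_1,w_1',w_1^{-1},w_1'^{-1},w_2,\ldots$. Fix a reduced word for each element of $W$. Then this sequence is
refined in a unique way to a gallery $\Gamma(\rho)$, whose type is the concatenation of the reduced words.
The gallery ends in $\mu(\rho)B$, so it is closed if and only if $\rho\in Y$.

\begin{dfn}
Given $w_1,w_1',\ldots,w_g,w_g'$ and a closed positively folded gallery $\delta$ of the corresponding type,
the associated {\it cell} is the set of $\rho\in\prod_i(Bw_iB\times Bw_i'B)$ such that $\Gamma(\rho)$ retracts
onto $\delta$.
\end{dfn}

We call a finite partition of a variety {\it filtrable} if the parts can be numbered so that the union of
the first $i$ parts is closed for every $i$.

\begin{thm}\label{cells}
The cells form a filtrable partition of $Y$ into $T$--stable subvarieties. Each cell is isomorphic to
$(\bc^*)^a\times\bc^b$, with $a+2b=D$.
\end{thm}
\begin{proof}
The cells are obtained by taking preimages of products of Bruhat cells twice in succession, so the
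partition is filtrable. Conjugation by $t\in T$ replaces $\Gamma(\rho)$ by $t\Gamma(\rho)$, so the cells
are $T$--stable.

Consider first one pair $(a_1,b_1)\in BwB\times Bw'B$. We can write uniquely $a_1=pnu$ and
$b_1=vmq^{-1}$, with $p\in U_w$, $q\in U_{w'^{-1}}$, $n\in\dot wT$, $m\in\dot w'T$ and $u,v\in U$.
Replace the coordinates $u,v$ by $x=uv$ and $y=q^{-1}u^{-1}$ (compare \cite{Me}). The four chambers are then
$$
pnB,\qquad pn\cdot xmB,\qquad pnxm\cdot yn^{-1}B,\qquad pnxmyn^{-1}p^{-1}\cdot qm^{-1}B .
$$
Factor $x=x'x''$ and $y=y'y''$, where $x'\in U_{w'}$, $x''\in U\cap w'Uw'^{-1}$, $y'\in U_{w^{-1}}$ and
$y''\in U\cap w^{-1}Uw$. Once $n,m,x'',y''$ are given, the coordinates $p,x',y',q$ parametrize one after
the other all chambers in the required position relative to the preceding one. Hence $BwB\times Bw'B$ is
isomorphic to the product of $T^2\times\bc^{2N-\ell(w)-\ell(w')}$ and the variety of all galleries of the
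corresponding type.

For $g$ pairs, the $i$--th part of $\Gamma(\rho)$ is the gallery of $(a_i,b_i)$, translated by an element
which depends only on the earlier pairs. Put $\ell=\sum_i(\ell(w_i)+\ell(w_i'))$. It follows that
$\prod_i(Bw_iB\times Bw_i'B)$ is the product of $T^{2g}\times\bc^{2gN-\ell}$ and the variety of all galleries of
a fixed type of length $2\ell$. By Lemma~\ref{fibre}, a cell has the stated form with
$a=2g\dim T+f$ and $b=2gN-\ell+h$. Since $f+2h=2\ell$, we get $a+2b=2g(\dim T+2N)=D$.
\end{proof}

\begin{exam}\label{sl2}
Let $G=SL_2$, $g=1$ and $W=\{1,s\}$. The pair $(w,w')=(1,1)$ gives the cell $B\times B$. The pairs $(s,1)$ and
$(1,s)$ each give one cell, with $\delta=(1,s,1)$. The pair $(s,s)$ gives two cells, with
$\delta=(1,s,1,s,1)$ and $\delta=(1,s,s,s,1)$. The last cell is $(\bc^*)^4\times\bc$ and the other four are
$(\bc^*)^2\times\bc^2$. Over a field with $q$ elements this makes $q(q^2-1)^2$ points, in agreement with the
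formula of Frobenius for the number of pairs with commutator in $B$.
\end{exam}

\section{The Form on a Cell}\label{form}
Fix a cell $C=A\times\bc^b$, where $A=(\bc^*)^a$.

\begin{lem}\label{log}
The restriction of $\omega$ to $C$ is the pull-back of a translation invariant form $\omega_A$ on $A$.
\end{lem}
\begin{proof}
The argument imitates the construction of the central extension of a Chevalley group by $K_2$.
Let $k$ be the function field of $C$, and let $\Omega_{\log}\subset\Omega^2_{k/\bc}$ be the $\bc$--span of the
forms $\dlog f_1\wedge\dlog f_2$, $f_i\in k^*$. The invariance of $(\,,)$ gives the cocycle identity
$(x|y)+(xy|v)=(y|v)+(x|yv)$. So the rule $(x,\sigma)(y,\tau)=(xy,\sigma+\tau+(x|y))$ defines a central
extension of $G(k)$ by $\Omega^2_{k/\bc}/\Omega_{\log}$. Write $\hat x=(x,0)$. Since $(x|x^{-1})=0$, we have
\begin{equation}\label{commutator}
\textstyle\prod_i[\hat a_i,\hat b_i]=(z\mu,2\omega).
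\end{equation}
The equality $\hat x\hat y=\widehat{xy}$ holds in each of the following three cases: if $x$ or $y$ is
constant; if $x,y\in B(k)$, because the pairing on $\Lb$ factors through $\Lt$; and if $x,y\in G(\bc(c))$ for
a single $c\in k$, because $dc\wedge dc=0$. In particular, the lifts of the elements of $B(k)$ form a subgroup
$\hat B$.

Let $E$ be the union of the sets $\hat B\hat{\dot w}\hat B$, $w\in W$. We claim that $E$ is stable under left
multiplication by $\hat{\dot s}$, for the reflection $s$ in a simple root $\alpha$. An element of $B(k)$ can be
written as $b'x_\alpha(c)$, with $b'$ and $\dot sb'\dot s^{-1}$ in $B(k)$. So it suffices to see that the lift of
$\dot sx_\alpha(c)\dot w$ lies in $E$. This follows from the Bruhat decomposition of $G(\bc(c))$ and the third case
above. Hence $E$ is a subgroup. It maps onto $G(k)$, and the preimage of $B(k)$ in $E$ is $\hat B$.

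Commutators do not depend on the choice of lifts, so the element (\ref{commutator}) belongs to $E$. As
$z\mu\in B(k)$, we conclude that $\omega\in\Omega_{\log}$. Thus $\omega$ is regular on $C$ and has logarithmic poles
along the boundary of $C$ in $(\bp^1)^{a+b}$. By the K\"unneth formula, such a form is a linear combination of
the $\dlog y_i\wedge\dlog y_j$, where $y_1,\ldots,y_a$ are the coordinates of $A$.
\end{proof}

The units on $C$ are the scalar multiples of the characters of $A$. Hence $F|_C$ is the projection to $A$,
followed by a translate of a homomorphism $A\rightarrow T$. In particular, $F(C)$ is a coset of a subtorus, and
$C\rightarrow F(C)$ is a fibre bundle in the classical topology. For $X\subset Y$ we write
$X_t=X\cap F^{-1}(t)$.

\begin{prop}\label{cellprop}
Suppose that $1\in F(C)$, so that $T_C=F(C)$ is a subtorus of $T$.
\begin{itemize}
\item[(i)] The form $\omega_A$ is nondegenerate.
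\item[(ii)] The Lie algebra of the stabilizer in $T$ of a point of $C$ is orthogonal to $\Lt_C$.
\item[(iii)] For $t\in T_C\cap\exp\Ld$, the module $H_c^*(C_t/T_C)$ is Lefschetz of centre $D-2\dim T_C$.
\end{itemize}
\end{prop}
\begin{proof}
At a point of $C_1$ the element $\mu$ is unipotent, so $\omega$ is nondegenerate on the tangent space of $G^{2g}$.
The radical of its restriction to $C$ has therefore dimension at most the codimension of $C$, which is
$D-a-b=b$ by Theorem~\ref{cells}. By Lemma~\ref{log} the radical contains the tangent space of $\bc^b$. This
proves {\it (i)}.

The torus $T$ acts on each unit by a character, so it acts on $A$ through a homomorphism $T\rightarrow A$, and
$C\rightarrow A$ is equivariant. Since $\mu$ has values in $B$, formula (\ref{moment}) reads
$\iota_\xi\omega_A=(\dlog F,\xi)$ for $\xi\in\Lt$. By {\it (i)}, the kernel of $\Lt\rightarrow\Lie A$ is thus
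$\Lt_C^\perp$, which gives {\it (ii)}.

The subspace $\Lt_C$ is rational, so $\Lt=\Lt_C\oplus\Lt_C^\perp$. Hence $T_C$ acts on $A$ with finite stabilizers
and with the same orbits as $T$. These orbits lie in the fibres $A_t$ of $F$, and by the formula above the tangent
space of a fibre is the $\omega_A$--orthogonal of the tangent space of an orbit. It follows that $A_t/T_C$ is a finite
disjoint union of tori of dimension $a'=a-2\dim T_C$, on which $\omega_A$ induces a translation invariant symplectic form.
The ring $H^*(C_t/T_C)=H^*(A_t/T_C)$ injects into $H^*(C_t)$, so by (K2) the class of this form is $\kappa$.
By Example~\ref{torus}, the module $H^*_c(C_t/T_C)$ is Lefschetz of centre $2(a'+b)-a'=D-2\dim T_C$.
\end{proof}

\section{Stability}\label{stability}
For a character $\theta$ of $T$ and a Levi subgroup $L\supset T$, let $\theta_L$ be the orthogonal projection of
$\theta$ onto the span of the roots of $L$. We fix a regular dominant character $\theta=\theta_G$ which is {\it generic}
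in the following sense: $\theta_{L_1}\ne\theta_{L_2}$ for all Levi subgroups $T\subset L_1\subsetneq L_2$. This excludes only
finitely many proper subspaces. Note that the rational character $\theta_L$ is again regular dominant and generic for $L$.

The variety $\cx=G^{2g}\times G/B$ is projective over an affine variety. We linearize the action of $G$ by the ample line
bundle on $G/B$ attached to $\theta$, and write $\cx^s$ for the semistable locus. Put
$$
Y^s=\{\rho\in Y\mid(\rho,B)\in\cx^s\}.
$$

\begin{lem}\label{stable}
The stabilizer of each point of $\cx^s$ has identity component $Z(G)^\circ$, and all orbits in $\cx^s$ are closed.
The map $F:Y^s\rightarrow z^{-1}T_0$ is smooth of relative dimension $D-N-r$. Every subtorus of $T_0$ acts on $Y^s$ with
finite stabilizers and admits a geometric quotient, the quotient map being affine.
\end{lem}
\begin{proof}
Let $(\rho,B)$ have a closed orbit in $\cx^s$. Its stabilizer is reductive and contained in $B$. So the identity component
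is a torus, which we may assume to lie in $T$. Let $L$ be the centralizer of this torus. Then $\rho\in L^{2g}$, so
$Z(L)^\circ$ fixes the semistable point $(\rho,B)$, and $\theta$ is trivial on $Z(L)^\circ$. This means $\theta_L=\theta$, hence $L=G$.
Thus the closed orbits have the maximal possible dimension, and all orbits are closed.

For $\rho\in Y^s$ the space $\Lc_\rho\cap\Lb$ is therefore the centre of $\Lg$, i.e., $\Lc_\rho^\perp+\Lu=\Lg'$. With
(\ref{image}) this gives the second claim. The third follows because $Y^s$ is closed in $\cx^s$, and hence affine over $\cx^s/G$.
\end{proof}

We recall the stratification of the unstable locus due to Kempf, Hesselink, Kirwan and Ness (see \cite{Ki}, \S\S12--13, and
\cite{HL}, \S2.1, for varieties projective over an affine variety). The set $\cx-\cx^s$ has a filtrable partition into
$G$--stable strata. Each stratum is attached to a cocharacter $\lambda$ of $T$ and a connected component $\mathcal Z$ of its fixed point set.
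Let $P=LU_P$ be the parabolic subgroup of $\lambda$. Let $\mathcal Z^s\subset\mathcal Z$ be the $L$--semistable locus, for the
linearization twisted by a suitable rational multiple of the character dual to $\lambda$. Let $\mathcal Z^+$ be the set of points whose
limit under $\lambda$ exists and lies in $\mathcal Z^s$. Then the action map identifies $G\times_P\mathcal Z^+$ with the stratum.
In particular, the stabilizer of a point of $\mathcal Z^+$ is contained in $P$.

\begin{prop}\label{strata}
The set $Y-Y^s$ has a filtrable partition into $T$--stable subvarieties $Y_\lambda$ with the following property. There is a
proper Levi subgroup $L\supset T$ such that $Y_\lambda$ contains $Y_L^s$ and admits a $T$--equivariant retraction
$Y_\lambda\rightarrow Y_L^s$, which commutes with $F$ and is a bundle of affine spaces of dimension $(D-D_L)/2$.
Here $Y_L^s$ is formed with $\theta_L$.
\end{prop}
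\begin{proof}
Let $Y_\lambda$ be the intersection of a nonempty stratum with $Y\times\{B\}$. After conjugating $\lambda$ by $W$ we may assume that
$\mathcal Z=L^{2g}\times L/B_L$. The subgroup $L$ is proper, because $Z(G)^\circ$ acts trivially on the line bundle.
The torus $Z(L)^\circ$ acts trivially on $\mathcal Z$, and $\mathcal Z^s$ is not empty. So the twisted character is trivial on
$Z(L)^\circ$, and is therefore equal to $\theta_L$. The attracting set of $\mathcal Z$ is $P^{2g}\times P/B_P$, where $B_P=B\cap P$.
Writing $\rho_L$ for the image of $\rho\in P^{2g}$ in $L^{2g}$, we find
$$
Y_\lambda=B\times_{B_P}Y_P\simeq(U\cap U_P^-)\times Y_P,\qquad
Y_P=\{\rho\in P^{2g}\mid\mu(\rho)\in B_P,\ \rho_L\in Y_L^s\}.
$$
We claim that the map $P^{2g}\rightarrow P/B_P$ induced by $\mu$ is a submersion along $Y_P$. Since $\lambda$ contracts $Y_P$ onto
$Y^s_L$, it suffices to check this at $\rho\in Y_L^s$, where all spaces are graded by $\lambda$. By (\ref{image}) we need
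$\Lc_\rho^\perp+\Lb$ to contain all of $\Lg$ in degrees $\ge0$. Equivalently, $\Lc_\rho\cap\Lu$ should vanish in degrees $\le0$.
Now $\Lc_\rho\cap\Lb$ is the Lie algebra of the stabilizer of $(\rho,B)$, so it has no part of negative degree. By
Lemma~\ref{stable} for $L$, its part of degree zero is the centre of $\Lie L$, which meets $\Lu$ trivially. This proves the claim.

Put $n=\dim U_P$ and $m=\dim(U\cap U_P^-)$, so that $\dim P/B_P=\dim L/B_L+m$. The variety $Y_P$ is smooth, and by \cite{BB}
the contraction $Y_P\rightarrow Y^s_L$ is a bundle of affine spaces, of dimension $2gn-m$. The fibres of
$Y_\lambda\rightarrow Y^s_L$ have therefore dimension $2gn=(D-D_L)/2$.
\end{proof}

\section{Vanishing Cycles}\label{vanishing}
We use the six operations on mixed Hodge modules \cite{Sa}, and all functors are derived. A complex is called {\it lisse} on an open set if its
cohomology sheaves are locally constant there.

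Let $S$ be a smooth variety, let $t\in S$, and let $f$ be a regular function with $f(t)=0$ and $df_t\ne0$. For a complex $K$ of
mixed Hodge modules on $S$, let $\Phi(K)$ be the total cohomology of the stalk at $t$ of the unipotent vanishing cycles of $K$
along $f$. We define its Hodge structure by Beilinson's construction \cite{Be}. Consider the logarithmic variation on $\bc^*$ whose
monodromy is a single unipotent Jordan block and whose graded pieces are $\bq(0),\ldots,\bq(-m)$. Let $\cj_m$ be its intermediate extension
to $\bc$, placed in degree $0$. Its stalk at $0$ is $\bq(0)$. If $i$ is the inclusion of $f^{-1}(0)$, then
\begin{equation}\label{phi}
\Phi(K)=\varinjlim_m H^*\big(i^!(K\otimes f^*\cj_m)\big)_t .
\end{equation}
This space has finite dimension. If $K$ is supported at $t$ in a neighbourhood of $t$, then $\Phi(K)=H^*(K_t)$. If near $t$ the complex $K$ is lisse on a
smooth closed subvariety on which $f$ is a submersion, and zero elsewhere, then $\Phi(K)=0$. For a morphism $p:X\rightarrow S$ we put
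$\Phi(X)=\Phi(p_!\bq_X)$. By a {\it tube} in $X$ we mean the preimage of a classical neighbourhood of $t$.

\begin{lem}\label{action}
Let $\kappa$ be a complex cohomology class of degree $2$ on a tube in $X$. Then $\Phi(X')$ is a $\kappa$--module for every locally closed
$X'\subset X$. If $X''\subset X'$ is closed, then
$$
\Phi(X'-X'')\rightarrow\Phi(X')\rightarrow\Phi(X'')\rightarrow\Phi(X'-X'')
$$
is a periodic exact sequence of $\kappa$--modules.
\end{lem}
\begin{proof}
The cup product with $\kappa$ acts functorially on complexes on the tube, so only the condition on weights needs a proof. The class $\kappa$ defines
an element of the stalk $H^2(p_*\bq_X)_t\otimes\bc$. The product $p_*\bq_X\otimes p_!\bq_{X'}\rightarrow p_!\bq_{X'}$ and the natural maps
$i^*K_1\otimes i^!K_2\rightarrow i^!(K_1\otimes K_2)$ exist for mixed Hodge modules. By (\ref{phi}), the pairing
$H^2(p_*\bq_X)_t\otimes\Phi(X')\rightarrow\Phi(X')$ is thus a morphism of mixed Hodge structures.

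It remains to see that $H^j(p_*\bq_X)_t$ has weights at most $2j$. If $X$ is smooth, extend $p$ to a proper map from a smooth variety in which the
complement of $X$ is a divisor with simple normal crossings. Then $H^j(p_*\bq_X)_t$ is an iterated extension of subquotients of groups
$H^{j-k}(E)(-k)$, where $E$ is the fibre over $t$ of a $k$--fold intersection of boundary components. As $E$ is complete, these have weights at most
$j+k\le2j$. The general case follows by induction on $\dim X$, from the Mayer--Vietoris sequence of a resolution of singularities.
\end{proof}

In the next two statements, a torus is said to act {\it almost freely} on $X$ if it preserves $p$, has finite stabilizers, and admits a geometric
quotient with affine quotient map.

\begin{lem}\label{gysin}
Let a torus $H$ act almost freely on $X$. Then $\Phi(X)=0$ if and only if $\Phi(X/H)=0$. If $p_!\bq_X$ is lisse on an open set, then so is $p_!\bq_{X/H}$.
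\end{lem}
\begin{proof}
By induction we may assume $H=\bc^*$. By the slice theorem, the direct image with compact supports of $\bq_X$ on $X/H$ has two cohomology sheaves, both
equal to $\bq$, in degrees $1$ and $2$. We get a Gysin sequence
$$
V^j(X)\rightarrow V^{j-2}(X/H)\rightarrow V^j(X/H)\rightarrow V^{j+1}(X)\rightarrow V^{j-1}(X/H),
$$
where $V^j$ is either the part of degree $j$ of $\Phi$, or the $j$--th cohomology sheaf of $p_!\bq$. Both claims follow from it by increasing induction on $j$.
\end{proof}

We come to the vanishing criterion. Its proof is a variant of the degeneration argument of Blanchard and Deligne \cite{Del}, with weights in place of degrees.

\begin{prop}\label{criterion}
Let $\bc^*$ act almost freely on $X$, and suppose that $\kappa$ underlies a $\bc^*$--equivariant class on a tube in $X$. If $\Phi(X)$ is Lefschetz, then $\Phi(X)=0$.
\end{prop}
\begin{proof}
Let $c$ be the centre of $\Phi(X)$. The variety $X^{(n)}=(X\times(\bc^{n+1}-\{0\}))/\bc^*$ over $S$ is a bundle over $\bp^n$ with fibre $X$. The equivariant
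class induces compatible classes on tubes in the $X^{(n)}$, which restrict to $\kappa$ on the fibres. The subvariety $X^{(n-1)}$ is closed in $X^{(n)}$, with
complement $X\times\bc^n$. So Lemma~\ref{action} provides an exact sequence of $\kappa$--modules
$$
\Phi(X)(-n)\longrightarrow\Phi(X^{(n)})\longrightarrow\Phi(X^{(n-1)})\buildrel\partial\over\longrightarrow\Phi(X)(-n).
$$
Assume by induction that $\Phi(X^{(n-1)})$ is an iterated extension of the modules $\Phi(X)(-j)$, $0\le j<n$. Their centres $c+2j$ are smaller than $c+2n$, so
$\partial=0$ by Lemma~\ref{linear} {\it (ii)}, and the induction continues. Hence $\dim\Phi(X^{(n)})=(n+1)\dim\Phi(X)$.

On the other hand, the fibres of $X^{(n)}\rightarrow X/\bc^*$ are quotients of $\bc^{n+1}-\{0\}$ by finite groups of scalars. By the slice theorem, the direct image with compact supports
of $\bq$ under this map has just two cohomology sheaves, both equal to $\bq$. Therefore $\dim\Phi(X^{(n)})\le2\dim\Phi(X/\bc^*)$ for all $n$, which forces $\Phi(X)=0$.
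\end{proof}

\section{Deformation to Unipotent Monodromy}\label{deform}
We now combine the two partitions of $Y$, the one into cells and the one into $Y^s$ and the unstable strata.

\begin{thm}\label{deformation}
If the ball $\Ld$ is small enough, then $F_!\bq_{Y^s}$ and $F_!\bq_{Y^s/T_0}$ are lisse on $\Delta=\exp(\Ld\cap\Lt_0)$. For every $t\in\Delta$, the module
$H^*_c(Y^s_t/T_0)$ is Lefschetz of centre $D-2r$.
\end{thm}

Before giving the proof we deduce Theorem B. Let $\wM_t=(G\times_BY^s_t)/G$, a closed subvariety of $\cx^s/G$. By Lemma~\ref{stable} it is an orbifold of pure
dimension $D-2N-2r$.

\begin{coro}\label{resolution}
The groups $H^*(\wM_t)$, $t\in\Delta$, form a variation of mixed Hodge structure, and each of them is Lefschetz of centre $\dim\wM_t$.
\end{coro}
\begin{proof}
The map $Y^s_t/T_0\rightarrow\wM_t$ induces an isomorphism in cohomology, because
$$
H^*(\wM_t)=H^*_{G'}(G\times_BY^s_t)=H^*_{T_0U}(Y^s_t)=H^*(Y^s_t/T_0).
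$$
We transport $\kappa$ by this isomorphism. The orbifold $Y^s_t/T_0$ has dimension $e=D-N-2r$, and $2e-(D-2r)=\dim\wM_t$. Now apply Poincar\'e duality to
Theorem~\ref{deformation}, recalling that a lisse mixed Hodge module is a variation of mixed Hodge structure \cite{Sa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deformation}]
We may assume that $z\in G'$, and by induction that the theorem holds for all proper Levi subgroups containing $T$.

\medskip\noindent{\it The pieces.}
By a {\it piece} we mean a cell or a stratum $Y_\lambda$. To a piece $X$ we attach a coset $T_X$ of a subtorus of $T_0$ which contains $F(X)$. For a cell it is $F(X)$,
and for a stratum with Levi subgroup $L$ it is $z^{-1}(T\cap L')$. Shrink $\Ld$ so that $T_X\cap\Delta$ is empty if $1\notin T_X$, and is equal to $\exp(\Ld\cap\Lt_X)$
otherwise. The pieces of the first kind can be ignored. Those of the second kind have the following properties:
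\begin{itemize}
\item[(a)] $F_!\bq_X$ is lisse on $T_X\cap\Delta$;
\item[(b)] for $t\in T_X\cap\Delta$, the module $H^*_c(X_t/T_X)$ is Lefschetz of centre $D-2\dim T_X$.
\end{itemize}
For cells this was shown in section~\ref{form}. For strata it follows from the theorem for $L$, from Proposition~\ref{strata} and from (K1): the affine bundle raises the
centre from $D_L-2\dim T_X$ to $D-2\dim T_X$.

Put $K=F_!\bq_{Y^s}$. Since $Y$ is partitioned into cells and $Y-Y^s$ into strata, (a) shows that $K|_\Delta$ lies in the triangulated category generated by the
constant sheaves on the sets $T_X\cap\Delta$.

\medskip\noindent{\it Reduction to a slice.}
For $t\in\Delta$ let $\Lambda(t)$ be the intersection of $\Lt_0$ and all $\Lt_X$ with $t\in T_X$. Suppose that $K$ is not lisse on $\Delta$. Among the points near which
it is not lisse, choose $t$ such that $\Lambda=\Lambda(t)$ has maximal dimension. Then $\Lambda\ne\Lt_0$. Let $H$ and $Z$ be the subtori of $T_0$ with Lie algebras
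$\Lambda$ and $\Lambda^\perp\cap\Lt_0$, so that $Z$ is not trivial.

Near $t$, the torus $T_0$ is the product of a ball in $H$ and a ball in $tZ$, and the generating sheaves are pulled back from the second factor. The pull-back functor
is fully faithful, so $K$ too is the pull-back of its restriction to $tZ$. Hence this restriction is not lisse near $t$. It is lisse on a punctured neighbourhood of $t$,
because $\Lambda(t')\supsetneq\Lambda$ for the points $t'$ of such a neighbourhood.

Let $S$ be an affine open neighbourhood of $t$ in $tZ$ which misses all $T_X$ not containing $t$. For $X\subset Y$ put $X_S=X\cap F^{-1}(S)$. If $t\in T_X$, then
$T_X\cap S$ is smooth at $t$ with tangent space $\Lt_X\cap\Lie Z$, and this space is zero precisely when $T_X=H$. Choose a nontrivial character $\chi$ of $Z$ whose differential
does not vanish on any of the nonzero spaces $\Lt_X\cap\Lie Z$. We apply section~\ref{vanishing} to $S$ and to the function $f(ty)=\chi(y)-1$.

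We claim that $\Phi(Y^s_S)\neq0$. All vanishing cycles of $K|_S$ near $t$ are unipotent, since this holds for the generating sheaves, and they are concentrated at $t$.
Suppose they are zero. The vanishing cycle functor is exact for the perverse t-structure, so it kills every perverse cohomology sheaf $\mathcal P$ of $K|_S$ near $t$.
The characteristic variety of $\mathcal P$ near $t$ lies in the union of the zero section and $T_t^*S$, and the multiplicity of $T^*_tS$ is the dimension of the vanishing cycles
along $f$ (see \cite{KS}, Chapters VIII--X). Thus the characteristic variety lies in the zero section, and $\mathcal P$ is lisse near $t$. This contradicts the choice of $t$, and proves the claim.

\medskip\noindent{\it The vanishing cycles are Lefschetz.}
Every cell $C$ which meets $Y_S$ satisfies $\Lambda\subset\Lt_C$. By Proposition~\ref{cellprop} {\it (ii)}, the torus $H$ has finite stabilizers on the affine variety $Y_S$, so it
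acts almost freely. The class $\kappa$ descends to a tube in $Y_S/H$. Put $c=D-2\dim H$, and let $X$ be a piece with $t\in T_X$. If $T_X\ne H$, then $\Phi(X_S)=0$ by (a) and the
choice of $\chi$, and so $\Phi(X_S/H)=0$ by Lemma~\ref{gysin}. If $T_X=H$, then $t$ is isolated in $T_X\cap S$, and $\Phi(X_S/H)=H^*_c(X_t/H)$ is Lefschetz of centre $c$ by (b).

We now use Lemma~\ref{action} and Lemma~\ref{linear} {\it (i)} three times. The partition into cells shows that $\Phi(Y_S/H)$ is Lefschetz of centre $c$. The partition into strata
shows the same for $\Phi((Y-Y^s)_S/H)$. Hence $\Phi(Y^s_S/H)$ is Lefschetz of centre $c$.

\medskip\noindent{\it The vanishing cycles are zero.}
Choose a subgroup $\bc^*\subset Z$. The map $H\times\bc^*\rightarrow T_0$ has finite kernel, so by Lemma~\ref{stable} this subgroup acts almost freely on $Y^s_S/H$. The class $\kappa$
is equivariant for it, since it comes from a $G$--equivariant class. Proposition~\ref{criterion} gives $\Phi(Y^s_S/H)=0$, and then $\Phi(Y^s_S)=0$ by Lemma~\ref{gysin}. This
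contradicts the claim above. Therefore $K$ is lisse on $\Delta$, and by Lemma~\ref{gysin} so is $F_!\bq_{Y^s/T_0}$.

\medskip\noindent{\it The fibres.}
It follows that the groups $H^*_c(Y^s_t/T_0)$ form a variation of mixed Hodge structure on $\Delta$. Its weight filtration and its Hodge numbers are locally constant, and $\kappa$ acts as an
endomorphism of the local system. So it suffices to prove the Lefschetz property for one $t\in\Delta$. Choose $t$ outside all $T_X\ne T_0$. Then $Y_t$ meets no unstable stratum, and it meets
only cells $C$ with $T_C=T_0$. The assertion follows from (b) and Lemma~\ref{linear} {\it (i)}.
\end{proof}

\begin{exam}
In Example~\ref{sl2}, with $z=1$, the variety $\wM_t$ is for generic $t$ the cubic surface $x_1^2+x_2^2+x_3^2-x_1x_2x_3=2+\operatorname{tr}t$. At $t=1$ this surface acquires four nodes, and
$\wM_1$ is its minimal resolution. The only pieces with $T_X=\{1\}$ are the cell $B\times B$ and a single unstable stratum. Both are isomorphic to $(\bc^*)^2\times\bc^2$, and
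Proposition~\ref{criterion} shows that their contributions to the vanishing cycles cancel.
\end{exam}

\section{Intersection Cohomology}\label{intersection}
It remains to pass from $\wM_1$ to $M$. We normalize intersection complexes so that they are generically equal to $\bq$ in degree $0$.

\begin{thm}\label{main}
Let $g\ge2$. Then $IH^*(M)$, with the cup product by $\kappa\in H^2(M,\bc)$, is Lefschetz of centre $d=\dim M$.
\end{thm}
\begin{proof}
The variety $G\times_BY_1$ consists of the pairs $(\rho,xB)$ with $\mu(\rho)\in xUx^{-1}$. In other words, it is the pull-back under $\mu$ of the Springer resolution of $\cu$. Passing to
quotients, we get a projective morphism $\pi:\wM_1\rightarrow M^u$. The class $\kappa$ on $\wM_1$ is the pull-back of the class of Lemma~\ref{descent}.

Let $O\subset M^u$ be the open set of irreducible classes. If $\rho$ is irreducible, then only central cocharacters have a limit at $\rho$, so all pairs $(\rho,xB)$ are semistable. The direct image of $\bq$
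under the Springer resolution contains the skyscraper sheaf at $1$, placed in degree $2N$, as an equivariant direct summand \cite{BM}. We pull back by $\mu$ and divide by $G'$, which has finite stabilizers
on the irreducible locus. It follows that $\bq_{M\cap O}[-2N]$ is a direct summand of $(\pi_*\bq)|_O$. Moreover, the fibres of $\pi$ over $M\cap O$ are finite quotients of $G/B$, so $R^{2N}\pi_*\bq$ is the
constant variation $\bq(-N)$ on $M\cap O$.

Since $\wM_1$ is an orbifold, the decomposition theorem \cite{Sa} writes $\pi_*\bq$ as a direct sum of shifted pure Hodge modules with strict supports. By Lemma~\ref{dense}, every irreducible component of $M$
meets $O$. By the preceding paragraph, each component is therefore the support of a summand which is generically a nonzero variation in degree $2N$, and this variation can only be $\bq(-N)$. Hence
$IC_M(-N)[-2N]$ is a direct summand of $\pi_*\bq$.

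The cup product with a class on $M^u$ respects every such decomposition. So $IH^*(M)(-N)$ is a direct summand of the $\kappa$--module $H^*(\wM_1)$. By Corollary~\ref{resolution} and Lemma~\ref{linear} {\it (i)},
the module $IH^*(M)$ is Lefschetz of centre
$$
\dim\wM_1-2N=D-2(2N+r)=D-2\dim G'=d .\qedhere
$$
\end{proof}

As $\kappa$ has cohomological degree $2$, this is Theorem C. Comparing dimensions in (\ref{chl}), we obtain for all reductive groups the symmetry which Hausel and Rodriguez-Villegas call curious Poincar\'e duality.

\begin{coro}
For $g\ge2$, the polynomial $P(q,x)=\sum_{i,j}\dim\Gr^W_{2i}IH^j(M)\,q^ix^j$ satisfies
$$
P(q,x)=(qx)^d\,P\Big(\frac1{qx^2},x\Big).
$$
\end{coro}

\begin{rem}
For $G=GL_n$ and $z$ a primitive $n$--th root of unity, Theorem~\ref{main} is Mellit's theorem for closed surfaces. It also covers $GL_n$ and $SL_n$ in every rank and degree, including for $SL_n$ the part of the
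cohomology on which the group $Z(G)^{2g}$ acts nontrivially.
\end{rem}

\end{document}
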